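\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\kk}{\mathbf k}
\newcommand{\one}{\mathbf 1}
\newcommand{\C}{\mathcal C}
\newcommand{\I}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\bS}{\mathbb S}
\newcommand{\la}{\lambda}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\uHom}{\underline{\operatorname{Hom}}}
\newcommand{\uEnd}{\underline{\operatorname{End}}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ver}{\operatorname{Ver}}
\newcommand{\FP}{\operatorname{FPdim}}
\newcommand{\Tr}{\operatorname{Tr}}
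\newcommand{\rk}{\operatorname{rk}}
\newcommand{\im}{\operatorname{im}}

\begin{document}

\title{Verbally prime algebras in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe all verbally prime T-ideals of the free associative algebra over an infinite field of characteristic $p>0$. As in Kemer's theorem in characteristic zero, the nonzero ones consist of the identities of envelopes of central simple algebras. These algebras now live in the higher Verlinde categories instead of supervector spaces, and the envelope depends on a system of subalgebras of their divided powers. We deduce that the PI exponent of a nonzero verbally prime T-ideal exists and is a Frobenius--Perron dimension. In every positive characteristic it can be irrational.
\end{abstract}

\maketitle

\section{Introduction}

Let $\kk$ be an infinite field of characteristic $p>0$, and let $F=\kk\langle x_1,x_2,\dots\rangle$ be the free associative algebra without unit. The polynomial identities of a $\kk$-algebra form a {\it T-ideal} of $F$, i.e., an ideal stable under all endomorphisms. A T-ideal $\I\ne F$ is {\it verbally prime} if it contains a product of two T-ideals only when it contains one of the factors. In characteristic zero, Kemer \cite{K1} showed that the nonzero verbally prime T-ideals are those of the Grassmann envelopes of finite dimensional simple superalgebras, and this result underlies the structure theory of PI algebras. In characteristic $p$ there are others, and their description is a long-standing open problem. We solve it by replacing supervector spaces with the higher Verlinde categories $\Ver_{p^n}$ of \cite{BEO}.

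In more detail, let $K\supset\kk$ be an algebraically closed field, and let $R$ be an {\it Azumaya algebra} in $\Ver_{p^n}(K)$, i.e., a nonzero unital algebra for which the natural map $R\otimes R^{\rm op}\to \uEnd(R)$ is an isomorphism. For instance, one can take $R=Y\otimes Y^*$ with $Y\ne0$. If $S$ is a commutative ind-algebra in $\Ver_{p^n}(K)$, then
$$
\Hom(\one,R\otimes S)
$$
is an ordinary algebra, which generalizes the Grassmann envelope. Since T-ideals in characteristic $p$ are not determined by their multilinear elements, one more datum is needed. It is an {\it admissible system} $R_\bullet$ of subalgebras $R_m\subset (R^{\otimes m})^{S_m}$, and it cuts out a subalgebra $\cE(R_\bullet)$ of $\Hom(\one,R\otimes S)$ for a suitable $S$. Our main result, Theorem \ref{main}, says that {\it the nonzero verbally prime T-ideals are exactly the ideals of identities of the algebras $\cE(R_\bullet)$}. The multilinear identities depend only on $R$. We do not determine when two such data give the same T-ideal, nor do we list the Azumaya algebras up to isomorphism.

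As an application, let $c_m(\I)$ be the dimension of the space of multilinear polynomials in $x_1,\dots,x_m$ modulo $\I$. We show in Theorem \ref{exponent} that for the T-ideal attached to $R_\bullet$,
\begin{equation}\label{expo}
\lim_{m\to\infty}c_m(\I)^{1/m}=\FP(R)\in\mathbb Z[2\cos(\pi/p^n)].
\end{equation}
In characteristic zero this limit, the {\it PI exponent}, is an integer for every nonzero T-ideal, as conjectured by Amitsur and proved by Giambruno and Zaicev \cite{GZ}. Formula \eqref{expo} shows that integrality fails for every $p$.

Our proof has parallels with the construction of $p$-adic dimensions by Etingof, Harman and Ostrik \cite{EHO}. Their idea is that the information which traces lose in characteristic $p$ is retained by symmetric and exterior powers, and that the relations among these are universal, so they can be read off from vector spaces. We do not need the $p$-adic dimensions themselves, but three of our steps resemble parts of this construction, and the last borrows its passage from traces to exterior powers. The products $\bS^\la X$ of dual symmetric powers, with the maps between them, turn a T-ideal into a monoidal category. Testing on vector spaces gives a determinant in this category, which lets us embed it into an abelian rigid one. Finally, the series $(1+z)^d$, which is nonconstant even when $p$ divides the positive integer $d$, supplies the invariants needed to pass to a finite tensor category. There we apply the finite case of the Benson--Etingof--Ostrik conjecture, recently proved in \cite{CF,OA}.

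Verbally prime T-ideals outside Kemer's list go back to Razmyslov, see \cite{Ra}. Kemer studied the general problem in \cite{K3}. The closest classification results known to us concern the multilinear components of the prime subvarieties of two particular varieties, those generated by $M_2$ (Kemer \cite{K4}) and by $M_{1,1}$ (Samoilov \cite{Sa}). A related link between prime ideals of $\kk S_\infty$ and tensor categories is studied by Coulembier \cite{C2}. Several of our tools also have predecessors. The forms of Cramer's rule in Subsection \ref{alt} are modeled on the work of Razmyslov \cite{Ra} and Zubrilin \cite{Z} on Capelli identities. The localization in Proposition \ref{hull} is the one used by O'Sullivan \cite{OS} for rigid categories in characteristic zero; see \cite{CS} for related flatness questions. The auxiliary Propositions \ref{MN} and \ref{finite} follow the program of \cite{C1,CEO2}, where maximal nilpotence was introduced and studied.

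Section 2 contains the proof of the classification. Section 3 gives examples, proves \eqref{expo}, and lists some questions.

\section{Verbally prime T-ideals}

\subsection{Preliminaries on tensor categories}\label{prelim}

All monoidal categories and functors are symmetric and $\kk$-linear, and the symmetry is denoted by $c$. Apart from categories of presheaves and ind-objects and their quotients, our categories are essentially small. A monoidal category is {\it integral} if $1_\one\ne0$ and $f\otimes g\ne0$ for all nonzero morphisms $f,g$.

An abelian rigid monoidal category in which $K=\End(\one)$ is a field has simple unit and exact tensor product, and is integral. If its objects have finite length, we call it a {\it tensor category} over $K$. We write $\ell(Y)$ for the length of $Y$, and put $\uHom(Y,Z)=Z\otimes Y^*$. An (ind-)object is {\it trivial} if it is a direct sum of copies of $\one$. As in \cite{EHO}, $S^mY$ and $\bS^mY$ are the coinvariants and the invariants of $S_m$ in $Y^{\otimes m}$, $SY=\bigoplus_m S^mY$, and $\bS^\la Y=\bigotimes_i\bS^{\la_i}Y$. A multilinear formula written with elements stands for the corresponding morphism.

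An {\it extension} of a tensor category is an exact monoidal functor to another one, possibly over a larger field. Extensions are faithful. We need the converse.

\begin{lemma}[\cite{CEOP}]\label{exact}
A faithful monoidal functor $\Phi$ between tensor categories is exact.
\end{lemma}

\begin{proof}
Let $E=(Y'\to Y\to Z)$ be a short exact sequence. Pulling back $Y\otimes Z^*\to Z\otimes Z^*$ along the coevaluation, we get an epimorphism $s:W\to\one$ such that $s\otimes1_Z$ lifts to $Y$. Hence the chain map $s\otimes 1:W\otimes E\to E$ is null-homotopic. So $\Phi(s)\otimes1$ vanishes on $\Phi(W)\otimes H^\bullet(\Phi(E))$. As $\Phi(s)\ne0$, this forces $H^\bullet(\Phi(E))=0$.
\end{proof}

In the rest of this subsection $K$ is algebraically closed. Recall from \cite[\S8]{De} the fundamental group $\pi$ of a tensor category $\C$. Its coordinate ring is the commutative Hopf ind-algebra
$$
H(\C)=\int^{M\in\C}M^*\otimes M,
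$$
with structure maps $\kappa_M:M^*\otimes M\to H(\C)$. We use the following facts.

(H1) For a commutative ind-algebra $A$, homomorphisms $H(\C)\to A$ correspond, by taking matrix coefficients, to tensor automorphisms of the functor $M\mapsto M\otimes A$ to $A$-modules. If $\C$ is generated by a self-dual object $X$, then the algebra $H(\C)$ is generated by the image of $\kappa_X$.

(H2) For a tensor subcategory $\C_1\subset\C$ (full and closed under subquotients), $H(\C_1)$ is a subalgebra of $H(\C)$. If $H(\C)$ has finite length then $\C$ is finite. Indeed, write $\C$ as the category of finite dimensional comodules over a coalgebra. Then $H(\C)$ is the image of the regular bicomodule under the exact faithful functor $\otimes:\C\boxtimes\C\to\C$, and $\C_1$ corresponds to a subcoalgebra.

(H3) The category of representations of $\pi$ in $\C$ is equivalent to $\C\boxtimes\C$, with the forgetful functor corresponding to $\otimes$.

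We also recall the categories $\Ver_{p^n}=\Ver_{p^n}(K)$ from \cite{BEO}. They are finite tensor categories. The category of tilting $SL_2$-modules modulo the tensor ideal generated by the $n$-th Steinberg module is a full monoidal subcategory of $\Ver_{p^n}$ containing all projective objects; note that it is defined over $\mathbb F_p$. The image $V$ of the two-dimensional module generates $\Ver_{p^n}$. We have $\FP(V)=2\cos(\pi/p^n)$, and all Frobenius--Perron dimensions lie in $\mathbb Z[2\cos(\pi/p^n)]$.

\begin{theorem}[\cite{CF,OA}]\label{CF}
Every finite symmetric tensor category over an algebraically closed field $K$ of characteristic $p$ admits an exact $K$-linear symmetric monoidal functor to $\Ver_{p^n}(K)$ for some $n$.
\end{theorem}

\subsection{Alternating powers}\label{alt}

Let $a_m=\sum_{\sigma\in S_m}{\rm sgn}(\sigma)\sigma$. Let $b_m$ be the signed sum of a set of representatives of $S_m/S_{m-1}$, and let $s_m$ be the transposition $(m,m+1)$. Decomposing $S_m$ into cosets, and $S_{m+1}$ into its two double cosets of $S_m$, we get
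\begin{equation}\label{cosets}
a_m=b_ma_{m-1},\qquad a_{m+1}=a_m-b_ms_ma_m\qquad(m\ge1).
\end{equation}
The {\it rank} $\rk Y$ of an object of a monoidal category is the supremum of those $m$ for which $a_m\ne0$ on $Y^{\otimes m}$. (For tensor categories this invariant is studied in \cite[\S4]{CEO1}.) A category has {\it finite rank} if each of its objects has finite rank.

De Concini and Procesi \cite{DP} proved that the kernel of $\kk S_m\to\End((\kk^d)^{\otimes m})$ is generated by $a_{d+1}$ (and is zero for $m\le d$), and that its dimension does not depend on the field. So identities can be tested on vector spaces:

\begin{lemma}\label{test}
If $\rk Y\le d$, then any element of $\kk S_m$ which vanishes on $(\kk^d)^{\otimes m}$ vanishes on $Y^{\otimes m}$. \qed
\end{lemma}

\begin{lemma}\label{rank}
Finiteness of rank is preserved by direct sums, tensor products and duals. In an abelian category with exact tensor product it is preserved by subquotients. In an abelian rigid category in which $\End(\one)$ is a field, $\ell(Y)\le\rk Y$.
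\end{lemma}

\begin{proof}
We may adjoin direct sums. Up to signs and permutations, the nonzero matrix entries of $a_m$ on $(Y\oplus Z)^{\otimes m}$ are the maps $a_i\otimes a_{m-i}$ on $Y^{\otimes i}\otimes Z^{\otimes m-i}$. So $\rk(Y\oplus Z)\le\rk Y+\rk Z$, with equality in an integral category. Lemma \ref{test} gives $\rk(Y^{\otimes2})\le(\rk Y)^2$, and $Y\otimes Z$ is a summand of $(Y\oplus Z)^{\otimes2}$. The cases of duals and subquotients are clear. Finally, for a finite filtration of $Y$ we have $\rk Y\ge\rk({\rm gr}\,Y)$, which is at least the number of nonzero layers.
\end{proof}

The next two lemmas are versions of Cramer's rule. In both, $\cP$ is an integral category of finite rank.

\begin{lemma}\label{cramer}
For any $f:Y\to Z$ in $\cP$ there are a nonzero morphism $s:U\to U'$ and a morphism $g:U\otimes Z\to U'\otimes Y$ with
$$
(1\otimes f)\circ g\circ(1\otimes f)=s\otimes f.
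$$
If $\cP$ is rigid, we may take $U'=\one$.
\end{lemma}

\begin{proof}
We may assume $f\ne0$. Let $r\ge1$ be maximal with $s:=a_rf^{\otimes r}\ne0$. By \eqref{cosets}, $s\otimes f=b_rs_ra_rf^{\otimes r+1}$. The right hand side has the required form with
$$
g=(b_r\otimes1_Y)\circ(f^{\otimes r-1}\otimes c_{Y,Z})\circ(a_r\otimes1_Z).
$$
In the rigid case, replace $U$ by $U'^*\otimes U$.
\end{proof}

Let ${\rm Im}\,\cP$ be the category of formal images. Its objects are the morphisms of $\cP$. A morphism from $f$ to $g$ is a morphism of $\cP$ which can be written both as $gu$ and as $u'f$, and the composite of $gu:f\to g$ with $vg:g\to h$ is $vgu$. The tensor product of $\cP$ makes ${\rm Im}\,\cP$ an integral monoidal category, containing $\cP$ via $Y\mapsto1_Y$.

Let $\rk Y=d\ge1$. Denote by $A_Y$ and $D_Y$ the images of $a_{d-1}$ on $Y^{\otimes d-1}$ and of $a_d$ on $Y^{\otimes d}$. We form them in $\cP$ if it is a tensor category, and in ${\rm Im}\,\cP$ otherwise. The identity of $Y^{\otimes d}$ induces $i:D_Y\to A_Y\otimes Y$, and $b_d$ induces $e:A_Y\otimes Y\to D_Y$.

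\begin{lemma}\label{det}
(i) The symmetry of $D_Y\otimes D_Y$ is the identity, and
\begin{equation}\label{zigzag}
(e\otimes1)\circ(1\otimes c_{Y,Y})\circ(i\otimes1)=1_{D_Y\otimes Y}.
\end{equation}

(ii) Suppose $\cP$ is a tensor category. Then $D_Y$ is invertible, and the morphism $A_Y\to\uHom(Y,D_Y)$ adjoint to $e$ is an epimorphism. If $u_j$ denotes the action of $u\in\uEnd(Y)$ on the $j$-th factor of $Y^{\otimes d}$, then $\sum_ju_j$ acts on $D_Y$ by $\Tr(u)$.
\end{lemma}

\begin{proof}
(i) The first statement holds for $Y=\kk^d$, hence in general by Lemma \ref{test}. The second is the equality $b_ds_da_d=a_d$ on $Y^{\otimes d+1}$, which follows from \eqref{cosets}.

(ii) Since the symmetry is trivial, the identity of $D_Y^*\otimes D_Y$ factors through $\one$. As $D_Y\neq0$, it is invertible. By \eqref{zigzag}, the adjoint of $i$ is a section of the adjoint of $e$. Finally, $\sum_ju_ja_d=b_du_da_d$, so $\sum_j u_j$ acts on $D_Y$ by $e(1\otimes u)i$. Composing \eqref{zigzag} with $1\otimes u$ and taking the trace over $Y$, we see that this equals $\Tr(u)$.
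\end{proof}

\subsection{Embeddings into tensor categories}

\begin{proposition}\label{hull}
Any integral monoidal category $\cP$ of finite rank admits a faithful monoidal functor to a tensor category of finite rank over some field $K\supset\kk$.
\end{proposition}

\begin{proof}
We first adjoin duals. If $D$ is an object with $c_{D,D}=1$, one can invert it: the symbols $Z\otimes D^{m}$, $m\in\mathbb Z$, with
$$
\Hom(Z\otimes D^m,Z'\otimes D^{m'})=\varinjlim_j\Hom(Z\otimes D^{\otimes m+j},Z'\otimes D^{\otimes m'+j})
$$
form a symmetric monoidal category (\cite[\S4]{Vo}). If the original category is integral and $D\ne0$, the transition maps are injective. So the new category is integral, and the functor to it is faithful. Starting from ${\rm Im}\,\cP$, invert in this way the objects $D_Y$ for all nonzero $Y\in\cP$, taking unions at limit stages. Then adjoin direct sums and summands, which preserves integrality.

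For $Y'=A_Y\otimes D_Y^{-1}$, the morphisms $i$ and $e$ give maps $\one\to Y'\otimes Y\to\one$. By \eqref{zigzag}, they satisfy the duality axiom for $Y$. The composite in the other duality axiom is then an idempotent on $Y'$, whose image is dual to $Y$. Thus $\cP$ maps faithfully to the full subcategory $\cQ$ of dualizable objects of finite rank. By Lemma \ref{rank}, $\cQ$ is an additive rigid integral category.

Let $\mathcal A$ be the abelian category of linear presheaves on $\cQ$, with Day convolution. The objects of $\cQ$ are compact projective generators of $\mathcal A$. They are dualizable, so tensoring with them is exact. Call $M\in\mathcal A$ {\it torsion} if for each $m:Y\to M$ with $Y\in\cQ$ there is a nonzero $s:W\to\one$ in $\cQ$ with $s\otimes m=0$. Since $\cQ$ is integral, torsion objects form a Serre subcategory closed under direct sums. By duality it is stable under tensoring with objects of $\cQ$, and hence with any object. Let $q:\mathcal A\to\mathcal B$ be the quotient functor.

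{\bf Claim 1.} For any $M\in\mathcal A$, the functor $N\mapsto q(M\otimes N)$ is exact.

We must show that for $N'\subset N$ the kernel of $M\otimes N'\to M\otimes N$ is torsion. Passing to filtered colimits, we may assume that $M$ is the cokernel of some $f:Y\to Z$ in $\cQ$. Then the kernel is $L/L'$, where
$$
L=(Z\otimes N')\cap\im(f\otimes1_N),\qquad L'=\im(f\otimes1_{N'}).
$$
Take $s:W\to\one$ and $g:W\otimes Z\to Y$ from Lemma \ref{cramer}. The morphisms $s\otimes1$ and $fg\otimes1_N$ agree on $W\otimes\im(f\otimes1_N)$, and the second one sends $W\otimes Z\otimes N'$ into $L'$. So $s\otimes1_{L/L'}=0$, which gives the claim.

The functors in Claim 1 kill torsion objects. Hence the tensor product descends to an exact tensor product on $\mathcal B$, and $q$ is monoidal. By integrality, the image of a nonzero morphism of $\cQ$ is not torsion, so $q$ is faithful on $\cQ$. A nonzero subobject of $\one$ in $\mathcal A$ contains the image of some nonzero $s:W\to\one$, so the quotient by it is torsion. Therefore $\one$ is simple in $\mathcal B$, and $K=\End_{\mathcal B}(\one)$ is a field.

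If $f$ is a morphism of dualizable objects of $\mathcal B$, exactness of the tensor product gives
$$
\Hom(M\otimes{\rm coker}f,N)=\Hom(M,N\otimes\ker f^*),
$$
compatibly with tensor products. So ${\rm coker}f$ and $\ker f^*$ are dual to each other. Let $\C\subset\mathcal B$ be the full subcategory generated by $q(\cQ)$ under direct sums, tensor products, duals, kernels and cokernels. It is abelian and rigid, and by Lemma \ref{rank} its objects have finite rank and finite length.
\end{proof}

For an object $Y$ of a tensor category, let $Y^0$ be the common kernel of all morphisms $Y\to\one$. Following \cite{CEO2}, call the category {\it maximally nilpotent} if $Y^0$ is nilpotent in $SY$ for all $Y$. This property passes to tensor subcategories.

\begin{proposition}\label{MN}
Any tensor category $\C$ of finite rank has a maximally nilpotent extension of finite rank over an algebraically closed field.
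\end{proposition}

\begin{proof}
In this proof all extensions have finite rank. Let $A\ne0$ be a commutative ind-algebra in $\C$ which is a domain, i.e., products of nonzero subobjects are nonzero. Then the category $\C_A$ of $A$-modules $Y\otimes A$, $Y\in\C$, is integral of finite rank, and $\C\to\C_A$ is faithful. Proposition \ref{hull} gives a faithful functor $\C_A\to\C'$, and $\C\to\C'$ is an extension by Lemma \ref{exact}. Taking $A=\overline K$, we get an extension whose ground field contains $\overline K$.

Let $h(Y)=\dim_K\Hom(Y,\one)$. This is the largest $r$ for which $Y$ maps onto $\one^{\oplus r}$. So it cannot decrease under extensions, and it is at most $\rk Y$. Hence in some extension $Y$ becomes {\it stable}, meaning that no further extension changes $h(Y)$. By Lemma \ref{rank}, the union of a chain of extensions is again an extension. So by transfinite induction there is an extension in which all objects of $\C$ are stable and whose ground field contains $\overline K$. Repeating this countably many times, we may assume that $K$ is algebraically closed and all objects of $\C$ are stable.

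Suppose that $Y^0$ is not nilpotent in $SY$. By Zorn's lemma, choose an ideal of $SY$ which is maximal among those containing no power of $Y^0$. The quotient $A$ is a domain, and $Y\to A$ is nonzero on $Y^0$. In the corresponding extension $\C'$ we obtain a morphism from the image of $Y$ to $\one$ which is nonzero on the image of $Y^0$. So $h(Y)$ has increased, a contradiction.
\end{proof}

\begin{proposition}\label{finite}
Let $\C$ be a maximally nilpotent tensor category of finite rank over an algebraically closed field $K$. If $\C$ is generated by one object $X$, then it is finite.
\end{proposition}

\begin{proof}
We begin with two consequences of maximal nilpotence.

{\bf Claim 2.} There are at most two invertible objects in $\C$ up to isomorphism, and $\dim\Ext^1(\one,\one)\le1$.

The sign $c_{L,L}=\pm1$ is a character of the group of invertible objects. If it equals $1$, then $L$ is not nilpotent in $SL$, so $L^0\ne L$ and $L\cong\one$. This proves the first statement.

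If the second fails, there is an extension $0\to U\to E\to\one\to0$ with $U=\one^{\oplus2}$ whose pushout $E_u$ along any nonzero $u:U\to\one$ is nonsplit. Put $c=c_{E,E}$, $\Lambda=\im(1-c)$ and $E_1=U\otimes E+E\otimes U$. As $(E\otimes E)/E_1=\one$, we have $\Lambda\subset E_1$, and $(1-c)E_1$ has colength at most $1$ in $\Lambda$. The involution $c$ exchanges the two summands of $E_1/(U\otimes U)$, so on this quotient $\ker(1+c)=\im(1-c)$. Since $1+c$ kills $\Lambda$, we conclude that
$$
\Lambda=(1-c)(U\otimes E)+T,\qquad T\subset U\otimes U,\quad\ell(T)\le1.
$$
A binary quadratic form over $K$ has a nontrivial zero, so some $u\ne0$ satisfies $(u\otimes u)(T)=0$. Then the image $\Lambda_u$ of $1-c$ on $E_u\otimes E_u$ is $(1-c)(\one\otimes E_u)$, which has length at most $1$. The exact sequences
$$
S^{m-1}E_u\otimes\Lambda_u\to S^mE_u\otimes E_u\to S^{m+1}E_u\to0
$$
show that $\ell_m=\ell(S^mE_u)$ satisfies $\ell_{m+1}\ge2\ell_m-\ell_{m-1}$. Hence $\ell_m\ge m+1$. On the other hand, $E_u^0=\one$ generates a nilpotent ideal of $SE_u$ with quotient $S\one$, so $\ell_m$ is bounded. This contradiction proves Claim 2.

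We may assume that $X$ is self-dual. Let $H=H(\C)$, and let $N\subset H$ be the ideal generated by $\kappa_X((X^*\otimes X)^0)$. It is nilpotent. By (H1), $O=H/N$ is a trivial ind-object, and is a finitely generated $K$-algebra. Every homomorphism from $H$ to an ordinary commutative $K$-algeb$ $ra kills $N$, so $O$ is a quotient Hopf algebra. Each $N^j/N^{j+1}$ is a quotient of $O\otimes((X^*\otimes X)^0)^{\otimes j}$. So by (H2) it suffices to show that $\dim_KO<\infty$.

{\bf Claim 3.} Any subobject $E\subset H$ of finite length generates a finite tensor subcategory of $\C$.

Let $z_M\in\End(M)\otimes O$ be the tensor automorphism corresponding to $H\to O$. It acts on $M^*\otimes M$ by $(z_M^{-1})^*\otimes z_M$. Since $\kappa_M(v^*\otimes1)=\kappa_M(1\otimes v)$ for all $v\in\End(M)$, it acts trivially on $H$. So it acts trivially on $M=E\oplus E^*$. This means that $\kappa_M-{\rm ev}_M\cdot1_H$ takes values in $N$. Hence the subalgebra generated by the image of $\kappa_M$ has finite length, and the claim follows from (H1) and (H2).

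{\bf Claim 4.} For any $x\in O$, some power $x^{p^v}$ lifts to $H^{\rm inv}=\Hom(\one,H)$.

We may assume $x\ne0$. Choose $E\subset H$ of finite length whose image in $O$ is the line $Kx\cong\one$. By Claim 3, the tensor category generated by $E$ has a nonzero projective object $P$, and $E\otimes P\to P$ has a section. This section defines an endomorphism $\psi$ of the $H$-module $H\otimes P$ which reduces to the scalar $x$ modulo $N$. Its trace reduces to $\dim(P)x$, which may be zero, so we pass to an alternating power.

Let $d=\rk P\ge1$. The endomorphism $(1+t\psi)^{\otimes d}$ of $H[t]\otimes P^{\otimes d}$ commutes with $S_d$, so it preserves $H[t]\otimes D_P$. As $D_P$ is invertible, it acts there by an element of $H^{\rm inv}[t]$. The reduction of this element modulo $N$ is
$$
(1+tx)^d=(1+t^{p^v}x^{p^v})^{d'},\qquad d=p^vd',\quad p\nmid d'.
$$
The coefficient of $t^{p^v}$ is $d'x^{p^v}$, which proves Claim 4.

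Since $O$ is finitely generated, there is a power $q$ of $p$ such that $x^q$ lifts for all $x\in O$, and $x^q=0$ for all nilpotent $x$. Let $q'$ be a power of $p$ with $(N\otimes H+H\otimes N)^{q'}=0$. Put $\theta(x)=h^{q'}$, where $h\in H^{\rm inv}$ is any lift of $x^q$. This is a well defined semilinear ring homomorphism $O\to H^{\rm inv}$, whose kernel is the nilradical. It commutes with the coproduct, because two elements of $\Hom(\one,H\otimes H)$ with the same image in $O\otimes O$ have the same $q'$-th power. Thus $\theta(O)\subset H$ is the coordinate ring of a smooth affine algebraic group $G$, of the same dimension as ${\rm Spec}\,O$.

By (H3), ${\rm Rep}\,G$ is a tensor subcategory of $\C\boxtimes\C$, whose objects become trivial under $\otimes$. If $L\boxtimes L'$ is a simple one, then $L\otimes L'$ is trivial and $\dim\Hom(\one,L\otimes L')\le1$. So $L$ is invertible and $L'\cong L^*$. By Claim 2, $G$ has at most two irreducible representations, so its identity component $G^\circ$ is unipotent.

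Suppose that $G^\circ\ne1$. Then it maps onto $\mathbb G_a$, so the space
$$
H^1(G,{\rm Ind}_{G^\circ}^GK)=\Hom(G^\circ,\mathbb G_a)
$$
is infinite dimensional. Hence so is $\Ext^1_{\C\boxtimes\C}(\one,L\boxtimes L^*)$ for some invertible $L$. But by the K\"unneth formula this space is $\Ext^1_\C(\one,\one)^{\oplus2}$ if $L\cong\one$, and is zero otherwise. This contradicts Claim 2. So $G$ is finite and $\dim_KO<\infty$.
\end{proof}

\subsection{The classification}

Let $R$ be an associative algebra in $\Ver_{p^n}(K)$, where $K\supset\kk$ is algebraically closed. The {\it shuffle product} $\bS^iR\otimes\bS^jR\to\bS^{i+j}R$ is the sum of representatives of $S_{i+j}/(S_i\times S_j)$.

\begin{definition}
An {\it admissible system} for $R$ is a sequence of subobjects $R_m\subset\bS^mR$, with $R_0=\one$ and $R_1=R$, such that

(a) $R_{i+j}\subset R_i\otimes R_j$;

(b) the shuffle product sends $R_i\otimes R_j$ into $R_{i+j}$;

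(c) $R_m$ is closed under the multiplication of $R^{\otimes m}$.
\end{definition}

For example, $R_m=\bS^mR$ is admissible. By (a), $\bigoplus_mR_m^*$ is a quotient algebra of $S(R^*)$. Let $S$ be the tensor product of countably many copies of it. For $\xi\in\Hom(\one,R\otimes S)$, let $\xi^{\otimes m}\in\Hom(\one,R^{\otimes m}\otimes S)$ be its tensor power over $S$. Define the {\it envelope}
$$
\cE(R_\bullet)=\{\xi\in\Hom(\one,R\otimes S):\ \xi^{\otimes m}\text{ lands in }R_m\otimes S\text{ for all }m\}.
$$
By (b) it is a subspace, and by (c) it is a subalgebra. Let $\I(R_\bullet)\subset F$ be its T-ideal of identities with coefficients in $\kk$.

As $\kk$ is infinite, T-ideals are multigraded. Let $f(x_1,\dots,x_r)$ have multidegree $\la$. Numbering the occurrences of each variable in each monomial from left to right, we get a multilinear polynomial $\widetilde f$ in $|\la|$ variables such that
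\begin{equation}\label{tilde}
f(y_1,\dots,y_r)=\widetilde f(y_1^{\otimes\la_1}\otimes\dots\otimes y_r^{\otimes\la_r})
\end{equation}
in any algebra. It defines a morphism $\widetilde f_R:R^{\otimes|\la|}\to R$. Put $R_\la=\bigotimes_iR_{\la_i}$.

\begin{lemma}\label{env}
We have $f\in\I(R_\bullet)$ if and only if $\widetilde f_R$ vanishes on $R_\la$.
\end{lemma}

\begin{proof}
The ``if'' part follows from \eqref{tilde}. Conversely, let $\xi_i$ be the coevaluation of $R$, with $R^*$ placed in the $i$-th factor of $S$. Then $\xi_i^{\otimes m}$ is the coevaluation of $R_m$, so $\xi_i\in\cE(R_\bullet)$. The element $f(\xi_1,\dots,\xi_r)\in\Hom(\one,R\otimes R_\la^*)$ is adjoint to the restriction of $\widetilde f_R$ to $R_\la$.
\end{proof}

We can now state and prove the classification.

\begin{theorem}\label{main}
A T-ideal $\I\subset F$ is nonzero and verbally prime if and only if $\I=\I(R_\bullet)$, where $R$ is an Azumaya algebra in $\Ver_{p^n}(K)$, for some $n$ and some algebraically closed field $K\supset\kk$, and $R_\bullet$ is an admissible system for $R$.
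\end{theorem}

\begin{proof}
Suppose $\I=\I(R_\bullet)$. As $\rk V\le2$, Lemma \ref{rank} shows that $\Ver_{p^n}$ has finite rank. So $\I$ contains a standard polynomial $\sum{\rm sgn}(\sigma)x_{\sigma(1)}\cdots x_{\sigma(m)}$. Also $x_1\notin\I$. An ideal of $R$ is stable under $\uEnd(R)$, so $R$ is simple, and $JRJ'\ne0$ for all nonzero subobjects $J,J'$. Let $f,g\notin\I$ be multihomogeneous polynomials in disjoint sets of variables, and let $x$ be a further variable. Then $fxg\notin\I$ by Lemma \ref{env}. Thus $\I$ is verbally prime.

Conversely, let $\I\ne0$ be verbally prime, and put $B=F/\I$. By an {\it operation} we mean a linear combination of maps $B^{\otimes a}\to B^{\otimes b}$ composed of permutations and multiplications of adjacent factors. Define a category whose objects are finite sequences $\la$ of positive integers, and whose morphisms $\la\to\mu$ are the operations $\phi:B^{\otimes|\la|}\to B^{\otimes|\mu|}$ with $\phi(\bS^\la B)\subset\bS^\mu B$. It is monoidal under concatenation. Call $\phi$ {\it invisible} if
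$$
g\big(\phi(\bS^\la B)\otimes B^{\otimes r}\big)=0
$$
for all $r\ge0$ and all operations $g:B^{\otimes|\mu|+r}\to B$. Invisible morphisms are closed under linear combinations, and under composition and tensor product with arbitrary morphisms. Let $\cP$ be the quotient category, and let $X=(1)$. This is an associative algebra in $\cP$.

{\bf Claim 5.} The category $\cP$ is integral of finite rank.

The identity of the unit object is not invisible, since $B\ne0$. If $\phi,\phi'$ are not invisible, the above formula gives nonzero subspaces $W,W'\subset B$ which are stable under all endomorphisms of $B$. Verbal primeness, applied to $B$ and the ideals generated by $W,W'$, gives $WBW'\ne0$. So $\phi\otimes\phi'$ is not invisible.

By a theorem of Kemer \cite{K2}, every PI algebra in characteristic $p$ satisfies all multilinear identities of some matrix algebra $M_N(\kk)$. As $a_{N^2+1}$ vanishes on the corresponding tensor power of $M_N(\kk)$, it is invisible. So $X$ has finite rank, and hence so does $X^{\otimes|\la|}$. An antisymmetrizer which is invisible for $X^{\otimes|\la|}$ is invisible for $\la$, since $\bS^\la B\subset B^{\otimes|\la|}$. This proves Claim 5.

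By Propositions \ref{hull} and \ref{MN}, there is a faithful monoidal functor $\Phi$ from $\cP$ to a maximally nilpotent tensor category of finite rank over an algebraically closed field $K$. Let $R=\Phi(X)$. The identity operation is a morphism $\iota_\la:\la\to X^{\otimes|\la|}$; let $R_m\subset R^{\otimes m}$ be the image of $\Phi(\iota_{(m)})$. All these objects lie in the tensor subcategory generated by $R$, which is finite by Proposition \ref{finite}. Using Theorem \ref{CF}, we transport them to some $\Ver_{p^n}(K)$ by an exact faithful functor.

We have $R_m\subset\bS^mR$, since $\sigma\iota_{(m)}=\iota_{(m)}$ in $\cP$ for $\sigma\in S_m$. Conditions (a), (b), (c) hold because the identity, the shuffle product and the componentwise multiplication are morphisms $(i+j)\to(i,j)$, $(i,j)\to(i+j)$ and $(m,m)\to(m)$. So $R_\bullet$ is admissible.

As $\kk$ is infinite, $\bS^\la B$ is spanned by the tensors occurring in \eqref{tilde}. Hence a polynomial $f$ of multidegree $\la$ lies in $\I$ if and only if $\widetilde f\iota_\la=0$ in $\cP$. By faithfulness, this means that $\widetilde f_R$ vanishes on $R_\la$. So $\I=\I(R_\bullet)$ by Lemma \ref{env}. It remains to prove the following.

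{\bf Claim 6.} The algebra $R$ has a unit and is Azumaya.

Let $M\subset\uEnd(R)$ be the unital subalgebra generated by left and right multiplications, and let $d=\rk X=\rk R$. As $a_d$ is not invisible, there is a multilinear polynomial
$$
f(x_1,\dots,x_d,y_1,\dots,y_r)=g\circ(a_d\otimes1)\notin\I.
$$
Its image in $R$ is $J_0=g(D_R\otimes R^{\otimes r})\ne0$. Viewed as an operator on $x_d$ depending on the other variables, $f$ takes values in $M$. By Lemma \ref{det}(ii), the image of this family of operators is $\uHom(R,J_0)$. Hence
$$
\uHom(R,J)\subset M,
$$
where $J=MJ_0$ is the ideal generated by $J_0$. It follows that every nonzero ideal of $R$ contains $J$. Verbal primeness gives $J_0RJ_0\ne0$, so $J^2\ne0$, and therefore $J^2=J$.

Let $M_J\subset M$ be the image of $J\otimes J^{\rm op}$. It is an ideal of $M$, so it contains $M_J\cdot\uHom(R,J)=\uHom(R,J^3)=\uHom(R,J)$. Restricting to $J$, we see that $J\otimes J^{\rm op}\to\uEnd(J)$ is an epimorphism. Comparing Frobenius--Perron dimensions, we find that it is an isomorphism.

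In particular, $J\otimes J^{\rm op}$ has a unit. Its left regular representation is $\rho\otimes\rho'$, where $\rho,\rho':J\to\uEnd(J)$ are the left and right multiplications. So $\rho\otimes\rho'$ is a monomorphism whose image contains $1_J\otimes1_J$. Hence $\rho$ and $\rho'$ are monomorphisms whose images contain $1_J$, i.e., $J$ has a unit. This unit is a central idempotent of $R$, so $R=J\oplus J'$ for an ideal $J'$. As $J'$ does not contain $J$, it is zero. Thus $R=J$, which proves Claim 6 and the theorem.
\end{proof}

\section{Properties of verbally prime T-ideals}

\subsection{Admissible systems}

By Lemma \ref{env}, the multilinear part of $\I(R_\bullet)$ consists of the polynomials $f$ with $f_R=0$. So Theorem \ref{main} also describes the multilinear components of verbally prime T-ideals. The remaining data sit in degrees which are powers of $p$, for the same reason that in \cite{EHO} the numbers $\dim\bS^{p^j}X$ determine all $\dim\bS^mX$.

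\begin{proposition}
An admissible system is determined by the subobjects $R_p,R_{p^2},\dots$.
\end{proposition}

\begin{proof}
If $m>1$ is not a power of $p$, then $p\nmid\binom mi$ for some $0<i<m$. The composite of the inclusion $R_m\subset R_i\otimes R_{m-i}$ with the shuffle product is multiplication by $\binom mi$. So $R_m$ is the image of $R_i\otimes R_{m-i}$ under the shuffle product.
\end{proof}

\begin{example}
1. For $p>2$ the category $\Ver_p$ contains the supervector spaces. If $R$ is a simple superalgebra and $R_m=\bS^mR$, then $S$ is a free supercommutative algebra, and we recover the identities of the algebras on Kemer's list.

2. Let $R=M_N(K)$, and let $R\supset B_1\supset B_2\supset\cdots$ be subalgebras, not necessarily unital. Consider the equations $\alpha(\xi)^{p^j}=0$, where $j\ge1$ and $\alpha$ runs over the linear forms vanishing on $B_j$. They are preserved by sums and products, so the graded dual of the corresponding quotient of $S(R^*)$ is an admissible system. We get verbally prime T-ideals with the same multilinear part as that of $M_N$. For $N=1$ these include the T-ideals generated by $[x_1,x_2]$ and $x_1^{p^j}$.
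\end{example}

\subsection{The PI exponent}

\begin{theorem}\label{exponent}
Let $\I=\I(R_\bullet)$ be as in Theorem \ref{main}. Then
$$
\lim_{m\to\infty}c_m(\I)^{1/m}=\FP(R).
$$
In particular, the PI exponent of any nonzero verbally prime T-ideal exists and is a cyclotomic integer.
\end{theorem}

\begin{proof}
For an algebra $A$ in $\Ver_{p^n}(K)$, let $r_m(A)$ be the dimension of the $K$-span of the monomial morphisms $x_{\sigma(1)}\cdots x_{\sigma(m)}:A^{\otimes m}\to A$. By Lemma \ref{env}, $c_m(\I)$ is the dimension of their $\kk$-span for $A=R$. We first show that for some constant $s$,
\begin{equation}\label{fields}
r_m(R)\le c_m(\I)\le(m+1)^sr_m(R).
\end{equation}
The left inequality is clear. Choose an epimorphism $\alpha:P\to R$ and a monomorphism $\beta:R\to P'$ with $P,P'$ projective, and lift the multiplication of $R$ to $\mu:P\otimes P\to P$. Composition with $\beta$ and $\alpha^{\otimes m}$ embeds $\Hom(R^{\otimes m},R)$ into $\Hom(P^{\otimes m},P')$. A monomial goes to a composite of a permutation, $m-1$ copies of $\mu$, and $\beta\alpha$.

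The projective objects and their tensor structure are defined over $\mathbb F_p$. So in $\mathbb F_p$-rational bases, the coordinates of this composite are polynomials over $\mathbb F_p$ of degree at most $m$ in the coordinates of $\mu$ and $\beta\alpha$. If there are $s$ of the latter, the values of these polynomials lie in a $\kk$-subspace of $K$ of dimension at most $(m+1)^s$. Projection to some $r_m(R)$ coordinates is injective on the $K$-span of the monomials, and \eqref{fields} follows.

Since $r_m(R)\le\ell(R^*\otimes R^{\otimes m})\le\FP(R)^{m+1}$, we only need a lower bound for $r_m(R)$. For an object $Y$, let $t_m(Y)$ be the dimension of the image of $KS_m$ in $\End(Y^{\otimes m})$. The growth of this sequence was considered in \cite[\S4]{CEO1}.

\begin{lemma}\label{tm}
For $Y\in\Ver_{p^n}$ we have $\liminf_m t_m(Y)^{1/2m}\ge\FP(Y)$.
\end{lemma}

\begin{proof}
The group $S_m$ acts diagonally on $Y^{\otimes m}\otimes Z^{\otimes m}$, so $t_m(Y\otimes Z)\le t_m(Y)t_m(Z)$. Also $t_m(Y^*)=t_m(Y)$, and $t_m$ does not increase on passing to an associated graded object or a summand. Let $e_j$ be the multiplicity of $\one$ in $Y^{\otimes j}\otimes Y^{*\otimes j}$. We obtain
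$$
t_m(Y)^{2j}\ge t_m(K^{e_j}).
$$
By \cite{DP}, the right hand side is the same as in characteristic zero, so by Schur--Weyl duality its $2m$-th root tends to $e_j$. Thus the lower limit in the lemma is at least $e_j^{1/2j}$. Finally, there are finitely many simple objects $L$, so
$$
e_j\ge\sum_L[Y^{\otimes j}:L]^2\ge\varepsilon\FP(Y)^{2j}
$$
with $\varepsilon>0$ independent of $j$. Now let $j\to\infty$.
\end{proof}

Let $E=R\otimes R^{\rm op}\cong R\otimes R^*$. A monomial morphism of $E$ is the tensor product of monomial morphisms of $R$ and $R^{\rm op}$. So, as in Regev's theorem \cite{Re},
\begin{equation}\label{regev}
r_m(E)\le r_m(R)r_m(R^{\rm op})=r_m(R)^2.
\end{equation}

Next we use the method of Razmyslov and Zubrilin for absorbing traces. Let $d=\rk E$. The monomial $x_1y_1x_2\cdots y_{d-1}x_d$ defines a morphism $E^{\otimes d}\to\uHom(E^{\otimes d-1},E)$. It is a permutation of factors $R$ and $R^*$, hence an isomorphism. So the alternation $f$ of this monomial in $x_1,\dots,x_d$ is nonzero on $E$. The operator $x\mapsto vxw$ on $E$ has trace $\Tr(v)\Tr(w)$, so Lemma \ref{det}(ii) gives
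$$
\sum_{j=1}^df(x_1,\dots,vx_jw,\dots,x_d,y)=\Tr(v)\Tr(w)f(x_1,\dots,x_d,y).
$$
Iterating, we see that the product of $f$ with an even number of traces of monomials is given on $E$ by an ordinary polynomial.

Under the identification $\End(R^{\otimes m})=\Hom(E^{\otimes m},\one)$, a permutation becomes a product of traces of monomials, one for each cycle (compare \cite[Lemma 2.1]{EHO}). For $m\ge2$ the permutations with an even number of cycles form a coset of the alternating group, so they span a subspace of dimension at least $t_m(R)/2$. Tensoring with the nonzero morphism $f_E$ is injective, so
$$
r_{m+2d-1}(E)\ge t_m(R)/2.
$$
Together with Lemma \ref{tm} and \eqref{regev}, this gives $\liminf_m r_m(R)^{1/m}\ge\FP(R)$, as required.
\end{proof}

\begin{example}
Let $p^n\ge5$ and $R=V\otimes V^*\in\Ver_{p^n}$. Then the PI exponent of $\cE(R_\bullet)$ is the irrational number $4\cos^2(\pi/p^n)$. For instance, we get $2+\sqrt2$ in characteristic $2$ and $(3+\sqrt5)/2$ in characteristic $5$. As $V$ comes from the two-dimensional tilting module, $R$ satisfies the multilinear identities of $M_2$. So these examples belong to the case studied by Kemer in \cite{K4}.
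\end{example}

\subsection{Questions}

We end with some points that our method leaves open.

\begin{question}
When do two admissible systems define the same T-ideal? Can one always take $K=\overline\kk$ in Theorem \ref{main}?
\end{question}

By Theorem \ref{exponent}, at least $\FP(R)$ is determined by the T-ideal.

\begin{question}
Does the PI exponent exist for every PI algebra in characteristic $p$? Is it a sum of Frobenius--Perron dimensions of Azumaya algebras in the categories $\Ver_{p^n}$?
\end{question}

This would be the full analogue of the theorem of \cite{GZ}.

\end{document}
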